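\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\mk}{\mathbf{k}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
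\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Whittaker functions and spherical cones]
{Class one Whittaker functions on split groups and archimedean $L$-factors of spherical cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For every split reductive group over $\bR$ or $\bC$ and every normal spherical complete intersection cone of its dual group, we evaluate a torus integral of the class one Whittaker function, or of its limit along a Levi subgroup. The value is exactly the quotient of $L$-factors given by the $p$-adic unramified computation. As an application, we obtain the archimedean $L$-factors of all multiplicity free representations, of the exterior cube for ${\rm PGL}(6)$, of the spin representation for ${\rm PGSp}(10)$, and of the standard representations for $G_2$, $F_4$, $E_6$ and $E_7$.
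\end{abstract}

\section*{Introduction}

At a finite place, the Casselman-Shalika formula turns the unramified computation of a Rankin-Selberg integral into a question on finite dimensional representations of the dual group. At an archimedean place no such reduction has been available, and each family of integrals has required its own calculation. The purpose of this paper is to supply the reduction for class one principal series representations. We prove the following.
\begin{itemize}
\item The $p$-adic identity attached to any spherical complete intersection of the dual group has an exact counterpart over $\bR$ and over $\bC$ (\S\ref{sec:main}).
\item This counterpart is completely explicit for all multiplicity free representations, and for a list of nilcones which includes cases of type $G_2$, $F_4$, $E_6$ and $E_7$ (\S\ref{sec:appl}).
\end{itemize}

\medskip

Let $G$ be a split reductive group with dual group $H$. Let $\Pi_\nu$ be an unramified principal series representation of $G$, and $W_\nu$ its $\rho$-shifted spherical Whittaker function. Take a representation $V$ of $H$ and a cone $X\subset V^*$ cut out by a regular sequence which spans a representation $E$ of $H$. Suppose that $X$ is normal and spherical, so that $\bC[X]=\bigoplus_{\lambda\in S}V_\lambda$ for a monoid $S$ of dominant weights. Over a $p$-adic field with uniformizer $\varpi$, the formula of \cite{CS} and the Koszul complex give
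\begin{equation}\label{eqn:padic}
\sum_{\lambda\in S}W_\nu(\lambda(\varpi))=\frac{L(\Pi_\nu,V)}{L(\Pi_\nu,E)}.
\end{equation}
Here the complex variables of the $L$-factors are absorbed in $\nu$. Many integral representations rest on an identity of this form. The cone is a vector space for the integrals on ${\rm GL}(n)\times{\rm GL}(m)$ and for the Bump-Friedberg integral \cite{BF}. It is singular for the integrals on classical groups, for the triple product and for the adjoint $L$-function of ${\rm GL}(3)$. Chen and Venkatesh \cite{CV} view such cones as the spectral side of a relative Langlands duality, and Chen \cite{Che} has classified the irreducible representations with spherical nilcone.

The archimedean version of \eqref{eqn:padic} goes back to conjectures of Bump \cite{Bu} and of Bump and Friedberg. Stade \cite{St1}, \cite{St2} proved it for ${\rm GL}(n)\times{\rm GL}(n-1)$, for the Bump-Friedberg integral and for ${\rm GL}(n)\times{\rm GL}(n)$. Ikeda \cite{Ik} treated the triple product, and Ishii and Stade \cite{IS1} treated ${\rm SO}(2n+1)\times{\rm GL}(n)$. Recent additions are ${\rm SO}(2n)\times{\rm GL}(n)$ and ${\rm Sp}(2n)\times{\rm GL}(n)$ \cite{IS2}, ${\rm GL}(4)\times{\rm GL}(2)$ \cite{CG}, and the adjoint $L$-function of ${\rm GL}(3)$ \cite{Is}. The main tools in these works are explicit integral formulas for the particular group and transformations of Barnes integrals. For ${\rm GL}(n)$ there is also a proof through the geometric RSK correspondence \cite{OSZ}.

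Class one formulas are also the first step toward test vectors for other generic representations. Hirano, Ishii and Miyazaki \cite{HIM} showed that certain components of the minimal $K$-type Whittaker functions on ${\rm GL}(4,\bR)$ are class one functions with shifted parameters, and went on to find test vectors for the Bump-Friedberg integral. They point out the absence of a general principle for such problems. Already in the class one case, a general principle has to answer two questions.
\begin{itemize}
\item[(a)] Which integral replaces the sum over $S$?
\item[(b)] How can it be evaluated without a Mellin-Barnes formula for $W_\nu$?
\end{itemize}

\medskip

Our answer to (a) is Theorem \ref{thm:main}. For $F=\bR$ or $\bC$ and $d_F=[F:\bR]$, it reads
\begin{equation}\label{eqn:intro}
\int_{A_X}W^I_\nu(a)\exp\Bigl(-d_F\pi\sum_{v\in\sigma_1}c_va^{2v}\Bigr)\,d^\times a=\frac{L(\Pi_\nu,V)}{L(\Pi_\nu,E)}.
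\end{equation}
Here $A_X$ is the real torus generated by $S$. The finite set $\sigma_1$ consists of the lattice points of the dual cone of $S$ on an explicit hyperplane, and the $c_v$ are non-negative integers. The set $I$ consists of the simple roots orthogonal to $S$. If $I$ is empty, then $W_\nu^I$ is $W_\nu$ itself. Otherwise $S$ lies on a wall of the Weyl chamber, and $W^I_\nu$ is the leading coefficient of $W_\nu$ at infinity in the direction of the corresponding Levi subgroup.

As for (b), we write the left hand side of \eqref{eqn:intro} as the integral of $e^{-\cP}$ over a positive orthant, where $\cP$ is a Laurent polynomial with positive coefficients. Such an integral is determined by the Laurent coefficients of $e^{\cP}$ (Lemma \ref{lem:Laurent}). We compute these coefficients in \S\ref{sec:maps} by measuring a space of polynomial maps $\bA^1\to X$ in two ways. The space is a complete intersection, so its volume is a quotient of factorials. When $X$ degenerates to a horospherical variety, the space breaks into zastava spaces, and their volumes add up to the required coefficient. No classification is used.

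Several ingredients come from elsewhere. The Laurent polynomial for $W_\nu$ is that of Givental, Rietsch \cite{Ri1}, \cite{Ri2} and Berenstein-Kazhdan \cite{BK}. Its relation with zastava spaces follows from \cite{Ha}, \cite{Bra}, \cite{La}, \cite{Chh} when $I=\emptyset$. For $I\ne\emptyset$ we use the mirror theorem in Chow's preprints \cite{Cho1}, \cite{Cho2}. Gerasimov, Lebedev and Oblezin \cite{GLO} proposed to regard gamma factors and parabolic Whittaker functions as volumes of spaces of maps. The use of degenerations in mirror symmetry goes back at least to \cite{BCKS}, and was suggested for spherical varieties in \cite{AB}. Spaces of maps to spherical varieties and their factorization are studied in \cite{GN} and \cite{SW}, and the comparison of compact and positive cycles at a critical point appears in \cite{GI}.

\medskip

In the last section we recover Stade's three formulas and those of Ishii and Stade for ${\rm SO}(2n+1)\times{\rm GL}(n)$ and ${\rm Sp}(2n)\times{\rm GL}(n)$, and we give formulas which appear to be new. For example, the class one Whittaker function on ${\rm PGSp}(10,\bR)$ satisfies
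\[
2^6\int_{\bR_+^5}W_\nu(y_1,\dots,y_5)K_s(2\pi y_5)\,(y_1y_2y_3^2y_4^2y_5)^{2s}\,\frac{dy}{y}
=\frac{L(s,\Pi_\nu,{\rm spin})}{\Gamma_\bR(4s)},
\]
with $32$ gamma factors in the numerator. The paper is confined to class one vectors and to torus integrals. A zeta integral which contains an additional unipotent integration needs a separate reduction to the torus, and we do not discuss that step.

\section{Basic objects}

\subsection{Groups and tori}

Let $F$ be $\bR$ or $\bC$, and put $d_F=[F:\bR]$. Let $G$ be a split connected reductive group with Borel subgroup $B=TN$ and opposite Borel subgroup $B^-$. Put $\Lambda=X_*(T)$ and $\Lambda^*=X^*(T)$. We write $\Delta\subset\Phi^+\subset\Lambda^*$ for the simple and the positive roots, $\rho$ for the half sum of $\Phi^+$, and $\sW$ for the Weyl group, with longest element $w_0$.

Fix a pinning $e_\alpha\colon\mathbb G_a\to N$ $(\alpha\in\Delta)$, and let $\chi_\alpha\colon N\to\mathbb G_a$ be the dual homomorphisms. We denote by $\bar w$ the standard representative of $w\in\sW$, built from $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Let $A=\Lambda\otimes\bR_+$. For $\xi\in\Lambda^*_\bC$, the character $a\mapsto a^\xi$ of $A$ is given by $\lambda(t)^\xi=t^{\ip{\lambda,\xi}}$.

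The dual group $H$ is taken over $\bC$. Its maximal torus $T_H$ has character group $\Lambda$, and its positive roots are the coroots $\beta^\vee$ $(\beta\in\Phi^+)$. Let $V_\lambda$ be the irreducible representation of $H$ with highest weight $\lambda$. For a representation $V$, let $\wt(V)$ be the multiset of its weights and $\det V\in\Lambda$ their sum.

For $I\subset\Delta$, let $L_I\subset G$ be the Levi subgroup with simple roots $I$, and $w_I$ the longest element of its Weyl group $\sW_I$. Let $\beta_1,\dots,\beta_\ell$ be the positive roots which are not roots of $L_I$. We set
\[
\varrho^I=\sum_{j=1}^\ell\beta_j^\vee,\qquad
\varrho_I=\varrho^\emptyset-\varrho^I,\qquad
h_j(\xi)=-\ip{\beta_j^\vee,\xi},
\]
and $A^I=\{a\in A\mid a^\alpha=1\ (\alpha\in I)\}$. For $\alpha\in\Delta\setminus I$ we have
\begin{equation}\label{eqn:two}
\ip{\varrho^I,\alpha}=2-\ip{\varrho_I,\alpha}\ge2,
\end{equation}
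with equality if and only if $\alpha$ is orthogonal to $I$. Let $U^I\subset H$ be the unipotent subgroup with roots $\beta_j^\vee$. Its exponential coordinates $u_1,\dots,u_\ell$ have weights $-\beta_1^\vee,\dots,-\beta_\ell^\vee$.

\subsection{Whittaker functions and $L$-factors}

We put
\[
\Gamma_F(s)=d_F\,(d_F\pi)^{-d_Fs/2}\,\Gamma(d_Fs/2),
\]
which is the usual $\Gamma_\bR(s)$ or $\Gamma_\bC(s)$. Let $K$ be the maximal compact subgroup of $G(F)$ attached to the pinning. For $\nu\in\Lambda^*_\bC$, the class one principal series representation $\Pi_\nu$ contains the function $\phi_\nu(nak)=a^{d_F(\nu+\rho)}$. Its $L$-factors are
\[
L(\Pi_\nu,V)=\prod_{\mu\in\wt(V)}\Gamma_F(\ip{\mu,\nu}).
\]
To get $L(s,\Pi_\nu,V)$, replace $H$ by $H\times\bC^\times$, with $\bC^\times$ acting by scalars, and $\nu$ by $(\nu,s)$.

Let $\psi(n)=\exp(2\pi\sqrt{-1}\sum_\alpha{\rm tr}_{F/\bR}\chi_\alpha(n))$. We use the self-dual measure on each root subgroup. The $\rho$-shifted class one Whittaker function is
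\[
W_\nu(a)=a^{-d_F\rho}\prod_{\beta\in\Phi^+}\Gamma_F(1+\ip{\beta^\vee,\nu})
\int_{N(F)}\phi_\nu(\bar w_0na)\psi(n)^{-1}\,dn\qquad(a\in A),
\]
continued to an entire function of $\nu$. On ${\rm PGL}(2,\bR)$ it equals $2K_{\ip{\alpha^\vee,\nu}/2}(2\pi a^\alpha)$. Let $W^{L_I}_0$ be the same function for the group $L_I$ and the parameter $0$. We define
\begin{equation}\label{eqn:defWI}
W^I_\nu(a)=\lim_{t\to\infty}\frac{W_\nu(a\,\varrho_I(t))}{W_0^{L_I}(\varrho_I(t))}\qquad(a\in A^I).
\end{equation}
The limit exists by Proposition \ref{prop:limit}. Note that $W_\nu^\emptyset=W_\nu$.

\subsection{Spherical complete intersections}\label{subsec:cones}

Let $V$ be a finite dimensional representation of $H$ for which the open cone
\[
\cC=\{\xi\in\Lambda^*_\bR\mid\ip{\mu,\xi}>0\ \ (\mu\in\wt(V))\}
\]
is not empty. Let $E\subset\bigoplus_{i>0}\Sym^iV$ be a finite dimensional subrepresentation, possibly zero. Put $R=\Sym V/(E)$ and $X=\Spec R$. We call $X$ a \emph{spherical complete intersection} if
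\begin{itemize}
\item $R$ is a normal domain of dimension $\dim V-\dim E$, and
\item $R=\bigoplus_{\lambda\in S}V_\lambda$ is multiplicity free.
\end{itemize}

Assume that this is the case. Let $M\subset\Lambda$ be the lattice generated by $S$, and $M^*$ its dual. We write $\xi\mapsto\bar\xi$ for the restriction $\Lambda^*_\bR\to M^*_\bR$. Let $\sigma\subset M_\bR^*$ be the dual cone of $S$. It is a strictly convex rational polyhedral cone. It contains the image of $\cC$, so it has interior points. The normality of $R$ implies $S=M\cap\sigma^\vee$. We attach to $X$ the data
\begin{gather*}
I=\{\alpha\in\Delta\mid\bar\alpha=0\},\qquad
\omega=\det V-\det E+\varrho^I,\\
\sigma_1=\{v\in\sigma\cap M^*\mid\ip{\omega,v}=1\}.
\end{gather*}
Lemma \ref{lem:omega} will show that $\omega\in M$ and that $\sigma_1$ is finite. The vectors $\bar\alpha$ $(\alpha\in\Delta\setminus I)$ lie in $\sigma$. A face of $\sigma$ is called \emph{colorless} if it contains none of them.

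Finally, let $A_X=M\otimes\bR_+\subset A^I$. If $m_1,\dots,m_r$ is a basis of $M$ and $a=\prod_im_i(t_i)$, we put
\[
a^v=\prod_it_i^{\ip{m_i,v}}\quad(v\in M^*),\qquad
\frac{da}{a}=\prod_i\frac{dt_i}{t_i},\qquad
d^\times a=(2d_F)^r\,\frac{da}a .
\]

\section{Whittaker functions and Laurent polynomials}

In this section $I$ is an arbitrary subset of $\Delta$. The results which we quote are stated in the literature for simple groups. They extend to $G$ because every function below is a product over the simple factors, times a character of the center.

\subsection{An integral representation}

Take a reduced expression $s_{\alpha_1}\cdots s_{\alpha_\ell}$ of $w^I=w_Iw_0$, and number the roots so that $\beta_j=s_{\alpha_1}\cdots s_{\alpha_{j-1}}\alpha_j$. For $x\in\bR_+^\ell$, put $n(x)=e_{\alpha_\ell}(x_\ell)\cdots e_{\alpha_1}(x_1)$. There is a unique $n'(x)$ in the unipotent radical of $L_IB$ such that
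\[
g(x)=n'(x)\,\bar w^I\,n(x)\in B^-.
\]
The torus component of $g(x)$ is $\gamma(x)=\prod_j\beta_j^\vee(x_j)^{-1}$, so that $\gamma(x)^\xi=\prod_jx_j^{h_j(\xi)}$. For $\alpha\in\Delta\setminus I$, let $P_\alpha(x)=\chi_\alpha(n'(x))$. Conjugation by $\varrho^\emptyset(t)$ shows that $P_\alpha$ is homogeneous of degree $1-\ip{\varrho^I,\alpha}$. We set
\begin{equation}\label{eqn:Psi}
\Psi^I_\xi(a)=\int_{\bR_+^\ell}(a\gamma(x))^\xi
\exp\Bigl(-\sum_jx_j-\sum_{\alpha\in\Delta\setminus I}a^\alpha P_\alpha(x)\Bigr)\frac{dx}{x}
\qquad(a\in A^I).
\end{equation}
This is the integral over the totally positive part of the geometric crystal of \cite{BK}, or equivalently of the mirror of \cite{Ri1}.

\begin{prop}[\cite{BK}, \cite{Ri2}, \cite{La}, \cite{Chh}, {\cite[\S\S4--6]{Cho2}}]\label{prop:known}
(i) Each $P_\alpha$ is a nonzero Laurent polynomial with positive coefficients. The origin is an interior point of the Newton polytope of $\sum_jx_j+\sum_\alpha P_\alpha$. The integral \eqref{eqn:Psi} converges for all $\xi\in\Lambda_\bC^*$, does not depend on the reduced expression, and is $\sW$-invariant in $\xi$.

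\noindent
(ii) We have $W_\nu(a)=d_F^{|\Phi^+|}\,\Psi^\emptyset_{d_F\nu/2}\bigl(a^2\varrho^\emptyset(d_F\pi)\bigr)$.
\end{prop}

We recall why the constant in (ii) is as stated. Let $\nu$ be real and strictly dominant. Both sides satisfy the radial Casimir equation (\cite[Theorem 1.1]{La}). After division by $a^{d_Fw_0\nu}$ they are bounded, and they tend to $\prod_{\beta\in\Phi^+}\Gamma_F(\ip{\beta^\vee,\nu})$ when all $a^\alpha$ tend to $0$. On the left this is the Gindikin-Karpelevich formula, and on the right it follows from \eqref{eqn:Psi} with $\xi=d_Fw_0\nu/2$. These properties determine the solution (\cite[\S2]{BO}).

\begin{prop}\label{prop:limit}
The limit \eqref{eqn:defWI} exists, and
\[
W^I_\nu(a)=d_F^{\,\ell}\,\Psi^I_{d_F\nu/2}\bigl(a^2\varrho^I(d_F\pi)\bigr).
\]
\end{prop}

\begin{proof}
We mark with $L$ the objects attached to the group $L=L_I$ and the empty set of simple roots, and we call their variables $y$. Put $\cP_L(y)=\sum_iy_i+\sum_{\alpha\in I}P^L_\alpha(y)$. By Proposition \ref{prop:known} (ii), it is enough to prove
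\begin{equation}\label{eqn:limit}
\Psi^\emptyset_\xi(a\varrho_I(t))\big/\Psi^L_0(\varrho_I(t))\longrightarrow\Psi^I_\xi(a)\qquad(t\to\infty).
\end{equation}

The element $(w^I)^{-1}$ maps $I$ into $\Delta$, and its representative respects the pinning on $I$. We use for $w_0$ the reduced expression given by $w_0=w^I\cdot(w^I)^{-1}w_Iw^I$. Then $\bar w_0n(x,y)=\bar w_In_L(y)\,\bar w^In(x)$, and therefore
\[
g(x,y)=g_L(y)g(x),\qquad n'(x,y)=g_L(y)n'(x)g_L(y)^{-1}\,n_L'(y).
\]
In particular $P_\alpha(x,y)=P_\alpha^L(y)$ for $\alpha\in I$. For $\alpha\notin I$, put $P_{\alpha,t}(x,y)=t^{\ip{\varrho_I,\alpha}}P_\alpha(x,ty)$. We have
\[
\varrho_I(t)\,g_L(ty)=\varrho_I(\sqrt t)\,g_L(y)\,\varrho_I(\sqrt t)^{-1}\longrightarrow\gamma_L(y),
\]
so $P_{\alpha,t}(x,y)$ tends to $\gamma_L(y)^\alpha P_\alpha(x)$. It decreases to this limit, because it is a Laurent polynomial in $t$ with positive coefficients.

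The substitution $y\to ty$ gives
\begin{gather*}
\Psi^L_0(\varrho_I(t))=\int e^{-t\cP_L(y)}\frac{dy}y,\qquad
\Psi^\emptyset_\xi(a\varrho_I(t))=\int e^{-t\cP_L(y)}\Theta_t(y)\frac{dy}y,\\
\Theta_t(y)=\int(a\gamma_L(y)\gamma(x))^\xi\exp\Bigl(-\sum_jx_j-\sum_{\alpha\notin I}a^\alpha P_{\alpha,t}(x,y)\Bigr)\frac{dx}x .
\end{gather*}
By dominated convergence, $\Theta_t$ tends locally uniformly to the function $\Theta_\infty$ obtained by replacing $P_{\alpha,t}$ by its limit. The statement on Newton polytopes in Proposition \ref{prop:known} and the inequality $e^{-u}\le k!\,u^{-k}$ show that $|\Theta_t|$ is bounded by a multiple of a power of $\cP_L$, uniformly in $t$. The function $\cP_L$ is proper and strictly convex in $\log y$. Let $y_0$ be its minimum point. By Laplace's method, the quotient in \eqref{eqn:limit} tends to $\Theta_\infty(y_0)$.

In the same way, $\Psi^L_\xi(\varrho_I(t))/\Psi^L_0(\varrho_I(t))$ tends to $\gamma_L(y_0)^\xi$. Hence $\gamma_L(y_0)$ is fixed by $\sW_I$. It lies in the subgroup of $A$ generated by the coroots of $L$, so it is trivial. Thus $\Theta_\infty(y_0)=\Psi^I_\xi(a)$.
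\end{proof}

\subsection{Zastava spaces}\label{subsec:zastava}

Let $\cA=\bigoplus_{i\ge0}\cA_i$ be a finitely generated graded algebra of dimension $n$ over the field $\cA_0$. The \emph{volume} of $\Spec\cA$ is the positive number
\[
\lim_{q\to1}(1-q)^n\sum_i(\dim\cA_i)q^i .
\]
It is the sum of the volumes of the $n$-dimensional components, counted with multiplicities. It is multiplicative on products, and unchanged by finite birational graded morphisms. For a complete intersection, it is the product of the degrees of the equations divided by the product of the degrees of the variables.

We regard $U^I$ as the open cell of the flag variety of $H$ of type $I$. For a dominant weight $\lambda$ orthogonal to $I$, the Borel-Weil theorem gives an embedding $V_\lambda\to\bC[U^I]$, $f\mapsto f^\flat$, which sends a chosen highest weight vector $f_\lambda$ to $1$. We have $V_\lambda^\flat V_{\lambda'}^\flat=V_{\lambda+\lambda'}^\flat$. In this subsection we also allow weights of the simply connected cover of $[H,H]$.

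A \emph{based map} is an element $u\in U^I(\bC(z))$ with $u(\infty)=1$. Let $g_\lambda$ be the least common monic denominator of the functions $f^\flat(u)$ $(f\in V_\lambda)$. Then $g_{\lambda+\lambda'}=g_\lambda g_{\lambda'}$, and $\deg g_\lambda=\ip{\lambda,b}$ for a unique element $b=\sum b_\alpha\alpha$ of
\[
\Lambda^I_+=\bigoplus_{\alpha\in\Delta\setminus I}\bZ_{\ge0}\,\alpha,
\]
called the degree of $u$. We attach to $u$ the polynomials $\zeta(f)=g_\lambda f^\flat(u)$ $(f\in V_\lambda)$. They are determined by those for fundamental weights $\lambda$. The \emph{zastava space} $Z^b$ is the closure of the set of all such $\zeta$ of degree $b$. It is an irreducible affine variety of dimension $\ip{\varrho^I,b}$ (see \cite{Bra}).

Let $\eta\in\Lambda^*$ be antidominant. We grade $\bC[Z^b]$ as follows: if $f\in V_\lambda$ has weight $\mu$, the coefficient of $z^i$ in $\zeta(f)$ has degree $\ip{\mu-\lambda,\eta}+\ip{\lambda,b}-i$. Let $J_b(\eta)$ be the volume of $Z^b$. Then $J_b$ is a rational function of $\eta$, regular on the closed antidominant chamber.

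\begin{thm}[{\cite[Theorem 1.11]{Cho2}, \cite[\S1.6]{Bra}}]\label{thm:mirror}
For $\xi$ outside a countable union of affine hyperplanes, we have the convergent expansion
\[
\Psi^I_\xi(a)=\sum_{w\in\sW_I\backslash\sW}a^{w\xi}\prod_{j=1}^\ell\Gamma(h_j(w\xi))
\sum_{b\in\Lambda^I_+}(-1)^{\ip{\varrho^I,b}}J_b(-w\xi)\,a^b .
\]
\end{thm}

Braverman identifies the $J_b$ with the coefficients of the equivariant $J$-function of the flag variety. The formula is then Chow's identity at $\hbar=1$, integrated over the flag variety by localization. The product of gamma functions is the $\widehat\Gamma$-class divided by the Euler class. The identity extends from small $\xi$ to general $\xi$, since the series are Frobenius solutions of a system which depends polynomially on $\xi$. For $I=\emptyset$ it is Hashizume's expansion \cite{Ha} of $W_\nu$, with the coefficients computed in \cite{Bra}.

We write $[x^m]\,\mathcal F$ for the coefficient of $x^m$ in a Laurent series $\mathcal F$.

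\begin{lem}\label{lem:coef}
For $b\in\Lambda_+^I$ and antidominant $\eta\in\Lambda^*$, we have
\[
[\gamma(x)^\eta]\ e^{x_1+\dots+x_\ell}\prod_{\alpha\notin I}\frac{P_\alpha(x)^{b_\alpha}}{b_\alpha!}
=\frac{J_b(\eta)}{\prod_jh_j(\eta)!}.
\]
\end{lem}

\begin{proof}
Write $\prod_\alpha P_\alpha^{b_\alpha}/b_\alpha!=\sum_mC_mx^{-m}$. By homogeneity, $C_m\ne0$ implies $\sum_jm_j=\ip{\varrho^I,b}-\sum_\alpha b_\alpha$.

Take a generic real $\xi$ far inside the antidominant chamber, and let all $a^\alpha$ $(\alpha\notin I)$ tend to $0$ at the same rate. The numbers $h_j(\xi)$ are large, so Taylor's formula can be used in \eqref{eqn:Psi} up to order $\sum b_\alpha$. In Theorem \ref{thm:mirror}, the terms with $w\notin\sW_I$ are of higher order. We compare the coefficients of $a^{\xi+b}$ and obtain
\[
(-1)^{\ip{\varrho^I,b}}J_b(-\xi)=(-1)^{\sum b_\alpha}\sum_mC_m\prod_j\frac{\Gamma(h_j(\xi)-m_j)}{\Gamma(h_j(\xi))}.
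\]
This is an identity of rational functions. Since $\Gamma(h-m)/\Gamma(h)=(-1)^m\Gamma(1-h)/\Gamma(1-h+m)$, it is equivalent to
\[
J_b(\eta)=\sum_mC_m\prod_j\frac{\Gamma(1+h_j(\eta))}{\Gamma(1+h_j(\eta)+m_j)},
\]
which is the claim.
\end{proof}

\subsection{A comparison lemma}

The next lemma converts identities between factorials into identities between gamma functions.

\begin{lem}\label{lem:Laurent}
For $i=1,2$, let $\cP_i$ be a Laurent polynomial in $x=(x_1,\dots,x_n)$ with positive coefficients, and let $p_i\in\bZ^n$. Assume the following.
\begin{itemize}
\item[(1)] The exponents of $\cP_i$ generate $\bZ^n$, and $p_i$ is an interior point of the cone which they span.
\item[(2)] There is a grading for which $\cP_i$ is homogeneous of degree $1$ and $x^{p_i}$ has degree $D$, where $D$ does not depend on $i$.
\item[(3)] $[x^{kp_1}]\,e^{\cP_1}=[x^{kp_2}]\,e^{\cP_2}$ for all positive integers $k$.
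\end{itemize}
Then, for $s>0$, the integrals $\int_{\bR_+^n}e^{-\cP_i(x)}x^{sp_i}\,dx/x$ $(i=1,2)$ converge and are equal.
\end{lem}

\begin{proof}
We drop the index $i$, and show that $D$ and the coefficients in (3) determine the integral. Put $\varphi(y)=\cP(e^y)-p\cdot y$ for $y\in\bR^n$. By (1), $p$ is a combination of all the exponents with positive coefficients. Hence $\varphi$ grows at least linearly, and its Hessian is positive definite. Let $\varphi_0=\varphi(y_0)$ be its minimum. By (2) and Cauchy's formula,
\begin{align}
s^{-sD}\int_{\bR_+^n}e^{-\cP}x^{sp}\,\frac{dx}x&=\int_{\bR^n}e^{-s\varphi(y)}\,dy,\label{eqn:real}\\
(2\pi)^nk^{kD}\,[x^{kp}]\,e^{\cP}&=\int_{[-\pi,\pi]^n}e^{k\varphi(y_0+\sqrt{-1}\vartheta)}\,d\vartheta.\label{eqn:compact}
\end{align}

Choose analytic coordinates $w$ near $y_0$ such that $\varphi=\varphi_0+|w|^2/2$, and write $dy=g(w)\,dw$. Laplace's method gives an asymptotic expansion $e^{-s\varphi_0}\sum_{j\ge0}g_js^{-n/2-j}$ of \eqref{eqn:real}. Here $g_j$ is the Gaussian integral of the part of $g$ of degree $2j$. The exponents generate $\bZ^n$, so the integrand of \eqref{eqn:compact} has maximal modulus only at $\vartheta=0$. The saddle point method, with $w$ replaced by $\sqrt{-1}w$, gives the expansion $e^{k\varphi_0}\sum_{j\ge0}(-1)^jg_jk^{-n/2-j}$ of \eqref{eqn:compact}. Since $g_0>0$, the coefficients in (3) determine $\varphi_0$ and all $g_j$.

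Let ${\rm v}(t)$ be the Lebesgue measure of $\{\varphi\le\varphi_0+t\}$. For small $t>0$, integration of the Taylor series of $g$ over a ball gives the convergent series
\[
{\rm v}(t)=\sum_{j\ge0}\frac{g_j\,t^{n/2+j}}{\Gamma(n/2+j+1)} .
\]
On each ray from $y_0$ the derivative of $\varphi$ is positive. Polar coordinates and the implicit function theorem therefore show that ${\rm v}$ is real analytic on $(0,\infty)$. So the $g_j$ determine ${\rm v}$. The right hand side of \eqref{eqn:real} equals $e^{-s\varphi_0}\int_0^\infty e^{-st}\,d{\rm v}(t)$, and the lemma follows.
\end{proof}

\section{Polynomial maps to spherical cones}\label{sec:maps}

From now on $X$ is a spherical complete intersection, and $I$ is the set defined in \S\ref{subsec:cones}.

\subsection{The horospherical degeneration}\label{subsec:degen}

We choose the highest weight vectors $f_\lambda\in R$ so that $f_\lambda f_{\lambda'}=f_{\lambda+\lambda'}$. Put $\hgt(\lambda)=\ip{\lambda,2\rho}$. Following \cite{Po}, we consider the finitely generated algebra
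\[
\cR=\bigoplus_{\lambda\in S}\epsilon^{\hgt(\lambda)}\bC[\epsilon]\,V_\lambda\subset R[\epsilon],\qquad\cX=\Spec\cR,
\]
and we identify $V_\lambda$ with $\epsilon^{\hgt(\lambda)}V_\lambda$. The family $\cX\to\bA^1=\Spec\bC[\epsilon]$ is flat. Over $\epsilon\ne0$ it is trivial with fiber $X$. The fiber $X_0$ at $\epsilon=0$ has coordinate ring
\begin{equation}\label{eqn:R0}
R_0=\bigoplus_{\lambda\in S}f_\lambda V_\lambda^\flat\subset\bC[M]\otimes\bC[U^I].
\end{equation}
The algebra $\cR$ has a non-negative grading, which we call the \emph{height}. A vector of weight $\mu$ in $V_\lambda$ has height $\hgt(\lambda-\mu)$, and $\epsilon$ has height $1$.

Let $\tau$ be a face of $\sigma$. Choose $m\in S$ with $\tau=\sigma\cap m^\perp$, and put
\[
\cX_\tau=\{f_m\ne0\}\subset\cX,\qquad I(\tau)=\{\alpha\in\Delta\mid\bar\alpha\in\tau\}.
\]
The local structure theorem (\cite[\S2]{Kn1}) gives an isomorphism
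\begin{equation}\label{eqn:LST}
\cX_\tau\cong U^{I(\tau)}\times\Sigma_\tau ,
\end{equation}
equivariant for the parabolic subgroup of type $I(\tau)$ and compatible with the height. The ring $\bC[\Sigma_\tau]$ consists of the $U^{I(\tau)}$-invariants. Thus it is the tensor product of $\bC[\epsilon]$ with the direct sum of the irreducible modules over the Levi subgroup generated by the $f_\lambda$ $(\lambda\in M\cap\tau^\vee)$. If $\tau$ is colorless, then $\bC[\Sigma_\tau]=\bC[\epsilon][M\cap\tau^\vee]$.

In particular, $\tau=\{0\}$ gives an open subset $\cX^\circ$ with
\begin{equation}\label{eqn:open}
\bC[\cX^\circ]=\bC[\epsilon][M][u_1,\dots,u_\ell].
\end{equation}
Modulo $\epsilon$, the $u_j$ generate the ideal of elements of positive height, so \eqref{eqn:open} agrees with \eqref{eqn:R0}. Let $x_\epsilon$ be the section of $\cX^\circ\to\bA^1$ defined by $u_j=0$ and $f_\lambda=1$. A vector of weight $\mu\notin M$ vanishes at $x_\epsilon$.

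\begin{lem}\label{lem:omega}
(i) The weight $\omega$ belongs to $S$ and is positive on $\sigma\setminus\{0\}$. We have $\ip{\omega,\bar\alpha}=\ip{\varrho^I,\alpha}\ge2$ for $\alpha\in\Delta\setminus I$, and $\ip{\omega,v}=1$ for the primitive generator $v$ of any colorless ray of $\sigma$.

\noindent
(ii) Modulo $M$, the multiset $\wt(V)$ is the union of $\wt(E)$, the weights $-\beta_j^\vee$ $(1\le j\le\ell)$, and $r$ zeros.
\end{lem}

\begin{proof}
By adjunction, the smooth locus of $X$ carries a nowhere vanishing form $\Omega$ of top degree and of weight $\det V-\det E$. Let $\Omega_M$ be an invariant volume form on $\Spec\bC[M]$. On the fiber of $\cX^\circ$ at $\epsilon=1$, the quotient of $\Omega$ by $du_1\wedge\dots\wedge du_\ell\wedge\Omega_M$ is a unit of weight $\omega$. Hence $\omega\in M$, and the unit is a multiple of $f_\omega$.

For a colorless ray $\tau$ with generator $v$, the variety $U^I\times\Spec\bC[M\cap\tau^\vee]$ is a smooth open subset of $X$. The form $\Omega_M$ has a simple pole along its boundary divisor, so $\ip{\omega,v}=1$. Since $\det V$ and $\det E$ are orthogonal to the roots, the value on $\bar\alpha$ is given by \eqref{eqn:two}. Thus $\omega$ is positive on every ray of $\sigma$, and (i) follows.

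The smooth point $x_1\in X$ is fixed by the subgroup of $T_H$ with character group $\Lambda/M$. The exact sequence $0\to E\to V\to T^*_{x_1}X\to0$ is equivariant for this subgroup. Together with \eqref{eqn:open}, it gives (ii).
\end{proof}

\subsection{The schemes $\cY_\theta$ and $\cM_\eta$}

Let $\theta\in\sigma\cap M^*$, and let $\sA$ be a $\bC[\epsilon]$-algebra. A \emph{map of degree $\theta$} over $\sA$ is a homomorphism $s\colon\cR\to\sA[z]$ of $\bC[\epsilon]$-algebras such that $s(f_\lambda)$ is monic of degree $\ip{\lambda,\theta}$ for all $\lambda\in S$. It extends to a homomorphism $\bC[\cX^\circ]\to\sA((z^{-1}))$. Let $\cY_\theta$ be the functor of maps of degree $\theta$ with $\deg s(u_j)<0$ for all $j$.

Let $\cC^-$ be the set of antidominant $\eta\in\cC\cap\Lambda^*_\bQ$ with $\bar\eta\in M^*$. For $\eta\in\cC^-$, let $\cM_\eta$ be the functor of maps of degree $\bar\eta$ with $\deg s(u_j)<h_j(\eta)$ for all $j$.

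These conditions bound the degrees of the images of generators of $\cR$. So $\cY_\theta$ and $\cM_\eta$ are affine schemes of finite type over $\bA^1$. By \eqref{eqn:open}, a homomorphism $s\colon\cR\to\sA[z]$ belongs to $\cM_\eta$ if and only if
\begin{equation}\label{eqn:leading}
\deg\bigl(s(f)-f(x_\epsilon)z^{\ip{\mu,\eta}}\bigr)<\ip{\mu,\eta}
\end{equation}
for every $\mu$ and every $f\in\cR$ of weight $\mu$. It suffices to impose \eqref{eqn:leading} on generators. We grade $\bC[\cM_\eta]$ by giving degree $\ip{\mu,\eta}-i$ to the coefficient of $z^i$ in $s(f)$, and degree $0$ to $\epsilon$. Each graded piece is a finitely generated $\bC[\epsilon]$-module. Put
\[
D(\eta)=\ip{\omega,\eta}+\sum_j\lceil h_j(\eta)\rceil .
\]

\begin{lem}\label{lem:M}
(i) Let $\cU_\eta$ be the affine space of polynomial maps $p\colon\bA^1\to U^I$ with $\deg u_j(p)<h_j(\eta)$. Then $(p,s)\mapsto p\cdot s$ is an isomorphism $\cU_\eta\times\cY_{\bar\eta}\cong\cM_\eta$.

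\noindent
(ii) The generic fiber of $\cM_\eta\to\bA^1$ has dimension at least $D(\eta)$. If equality holds and $\eta\in\Lambda^*$, then its volume is
\[
\prod_{\mu\in\wt(E)}\ip{\mu,\eta}!\Big/\prod_{\mu\in\wt(V)}\ip{\mu,\eta}!\ .
\]
\end{lem}

\begin{proof}
The number $h_j(\eta)$ is non-negative and additive in $\beta_j^\vee$. So the conditions $\deg u_j<h_j(\eta)$ define a subgroup of $U^I(\sA((z^{-1})))$. Root by root, its Lie algebra is the direct sum of its polynomial part and of the part of negative degree, and both are subalgebras. By induction on the heights of roots, each element of the subgroup is uniquely a product $pu$, with $p\in\cU_\eta(\sA)$ and $u$ of negative degree. This proves (i).

On the generic fiber we impose \eqref{eqn:leading} on a weight basis of $V$. This leaves $\sum_{\wt(V)}\lceil\ip{\mu,\eta}\rceil$ unknown coefficients. For $f\in E$ of weight $\mu$ we have $f(x_\epsilon)=0$, so the condition $s(f)=0$ consists of $\lceil\ip{\mu,\eta}\rceil$ homogeneous equations of positive degree. The number $\lceil\ip{\mu,\eta}\rceil-\ip{\mu,\eta}$ depends only on $\mu$ modulo $M$. By Lemma \ref{lem:omega} (ii) and the definition of $\omega$, the number of unknowns minus the number of equations is $D(\eta)$. If $\eta\in\Lambda^*$, the unknowns or equations belonging to $\mu$ have degrees $1,2,\dots,\ip{\mu,\eta}$. This proves (ii).
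\end{proof}

\subsection{The special fiber}

Let $\cY_{\theta,0}$ be the fiber of $\cY_\theta$ at $\epsilon=0$. Let $\cT(\theta)$ be the set of pairs $(b,\mk)$ such that
\[
\bar b+\sum_vk_vv=\theta .
\]
Here $b\in\Lambda^I_+$, and $\mk=(k_v)$ is a family of non-negative integers indexed by the nonzero $v\in\sigma\cap M^*$. This set is finite by Lemma \ref{lem:omega}. Let $\cT_1(\theta)$ be the subset where $\mk$ is supported on $\sigma_1$.

We write $\bA^{(k)}$ for the space of monic polynomials of degree $k$. For $(b,\mk)\in\cT(\theta)$ we have a morphism
\begin{equation}\label{eqn:param}
Z^b\times\prod_v\bA^{(k_v)}\longrightarrow\cY_{\theta,0},\qquad
(\zeta,(q_v))\longmapsto s,
\end{equation}
given by $s(f)=\zeta(f)\prod_vq_v^{\ip{\lambda,v}}$ for $f\in V_\lambda$. Let $Y_{b,\mk}$ be its image. We call a point of the source, and also its image, \emph{general} if $\zeta$ comes from a based map $u$ and $\prod_vq_v$ has simple roots, none of which is a pole of $u$.

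\begin{lem}\label{lem:components}
The morphism \eqref{eqn:param} is finite and birational onto $Y_{b,\mk}$. We have $\dim\cY_{\theta,0}\le\ip{\omega,\theta}$. The components of dimension $\ip{\omega,\theta}$ are the $Y_{b,\mk}$ with $(b,\mk)\in\cT_1(\theta)$, and they are pairwise distinct.
\end{lem}

\begin{proof}
Let $s$ be a $\bC$-point of $\cY_{\theta,0}$. The functions $s(u_j)$ define a based map $u$, of some degree $b$. By \eqref{eqn:R0} we have $s(f)=s(f_\lambda)f^\flat(u)$ for $f\in V_\lambda$, so $g_\lambda$ divides $s(f_\lambda)$. The order of $s(f_\lambda)/g_\lambda$ at a point of $\bA^1$ is additive and non-negative on $S$. It therefore defines an element of $\sigma\cap M^*$. Let $q_v$ be the product of the $z-z_i$ over the points $z_i$ where this element is $v\ne0$. This exhibits $s$ as a point of some $Y_{b,\mk}$.

Applied to a general point, the same procedure recovers $b$, $\mk$, $\zeta$ and the $q_v$. Hence \eqref{eqn:param} is generically injective, and its images are distinct.

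Both sides of \eqref{eqn:param} are cones under the rescaling of $z$. Suppose that $s$ is the vertex. Then $s(f_\omega)$ is a power of $z$, and $s$ kills the other weight vectors in $V_\omega$. Since $\omega$ is positive on every $v$ and on every $\alpha\notin I$, the point $(\zeta,(q_v))$ is also the vertex. So \eqref{eqn:param} is finite. Finally, Lemma \ref{lem:omega} gives
\[
\dim Y_{b,\mk}=\ip{\varrho^I,b}+\sum_vk_v=\ip{\omega,\theta}-\sum_vk_v(\ip{\omega,v}-1),
\]
and the remaining assertions follow.
\end{proof}

\subsection{Multiplicities}\label{subsec:mult}

Let $v\in\sigma_1$. For a map of degree $v$ we have $s(f_\omega)=z-z_0$ with some $z_0$. By translation,
\[
\cY_v\cong\bA^1\times\Spec\cB_v,
\]
where $\Spec\cB_v$ is the subscheme $z_0=0$. The set $\cT(v)$ has one element. So $\cB_v/\epsilon\cB_v$ is an Artinian local ring, whose point is the map
\[
s_v\colon\ f_\lambda\mapsto z^{\ip{\lambda,v}},\quad u_j\mapsto0 .
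\]
The height is a non-negative grading of $\cB_v$ in which $\epsilon$ has degree $1$. By the graded Nakayama lemma, $\cB_v$ is a finite $\bC[\epsilon]$-module. We define
\begin{equation}\label{eqn:defc}
c_v={\rm rank}_{\bC[\epsilon]}\,\cB_v=\dim_\bC\cB_v/(\epsilon-1)\cB_v .
\end{equation}
In words, $c_v$ counts with multiplicities the polynomial maps $s\colon\bA^1\to X$ of degree $v$ with $s(f_\omega)=z$ and $\deg s(u_j)<0$. Put $\widehat\cB_v=\cB_v\otimes_{\bC[\epsilon]}\bC[[\epsilon]]$.

\begin{lem}\label{lem:local}
Let $(b,\mk)\in\cT_1(\theta)$. The completed local ring of $\cY_\theta$ at a general point of $Y_{b,\mk}$ is a power series ring over $\bigotimes_v\widehat\cB_v^{\otimes k_v}$, the tensor products being taken over $\bC[[\epsilon]]$.
\end{lem}

\begin{proof}
Choose a subtorus $T'\subset T_H$ which maps isogenously onto $\Spec\bC[M]$. Put $Q=U^IT'$, and let $\gq$ be its Lie algebra. By \eqref{eqn:open}, $\cX^\circ$ is the product of $\bA^1$ and a homogeneous space of $Q$ with finite stabilizers.

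Let $s$ be any $\bC$-point of $\cY_{\theta,0}$, and let $z_1,\dots,z_n$ be the distinct roots of $s(f_\omega)$. Let $\sA$ be an Artinian local $\bC[[\epsilon]]$-algebra with maximal ideal $\gm$ and residue field $\bC$. We define
\[
\cD_i(\sA)=\exp(\gm\otimes\gq[[z-z_i]])\big\backslash
\{\text{lifts of $s$ to $\cX(\sA[[z-z_i]])$}\}.
\]
Up to isomorphism, this functor depends only on the $Q(\bC[[z-z_i]])$-orbit of the arc of $s$ at $z_i$. We claim that restriction to the formal discs is a bijection
\begin{equation}\label{eqn:factor}
\{\text{lifts of $s$ to $\cY_\theta(\sA)$}\}\cong\prod_i\cD_i(\sA).
\end{equation}

Away from the $z_i$, the map $s$ takes values in $\cX^\circ=\{f_\omega\ne0\}$. There the product structure gives a constant lift $s'$. Every lift over $\bA^1\setminus\{z_1,\dots,z_n\}$ is of the form $g\cdot s'$ for a unique $g\in\exp(\gm\otimes\gq[z,s(f_\omega)^{-1}])$, and the same holds over each punctured formal disc. The conditions at $z=\infty$ in the definition of $\cY_\theta$ say that $g\in\exp(\gm\otimes\gq_-)$, where $\gq_-\subset\gq[z,s(f_\omega)^{-1}]$ is the subalgebra of elements vanishing at $\infty$. Partial fractions give a decomposition into subalgebras
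\[
\bigoplus_i\gq((z-z_i))=\Bigl(\bigoplus_i\gq[[z-z_i]]\Bigr)\oplus\gq_- .
\]
By induction on the powers of $\gm$, the group $\exp(\gm\otimes\gq_-)$ maps bijectively onto
\[
\prod_i\exp(\gm\otimes\gq[[z-z_i]])\big\backslash\exp(\gm\otimes\gq((z-z_i))).
\]
The lift $g\cdot s'$ is polynomial if and only if it is regular at each $z_i$, and regularity at $z_i$ depends only on the $i$-th coset. This proves \eqref{eqn:factor}.

We first apply \eqref{eqn:factor} to $s_v\in\cY_v$. It shows that the functor $\cD_v$ of the arc $s_v$ is represented by $\widehat\cB_v[[z_0]]$.

Now let $s$ be a general point of $Y_{b,\mk}$. If $z_i$ is a root of $q_v$, then $u$ is regular at $z_i$ and $s(f_\lambda)$ has order $\ip{\lambda,v}$ there. So the arc at $z_i$ lies in the orbit of $s_v$, and $\cD_i\cong\cD_v$. Otherwise $z_i$ is a pole of $u$, and $s(V_\omega)$ does not vanish at $z_i$. Then an $H$-translate of the point $s(z_i)$ lies in $\cX^\circ$. Hence $\cX\to\bA^1$ is smooth at $s(z_i)$, and $\cD_i$ is formally smooth. By \eqref{eqn:factor}, the completed local ring at $s$ is formally smooth over $\bigotimes_v\widehat\cB_v^{\otimes k_v}$, so it is a power series ring over this algebra.
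\end{proof}

\begin{prop}\label{prop:volume}
(i) For $\eta\in\cC^-\cap\Lambda^*$, we have
\[
\sum_{(b,\mk)\in\cT_1(\bar\eta)}\frac{J_b(\eta)}{\prod_jh_j(\eta)!}\prod_{v\in\sigma_1}\frac{c_v^{k_v}}{k_v!}
=\frac{\prod_{\mu\in\wt(E)}\ip{\mu,\eta}!}{\prod_{\mu\in\wt(V)}\ip{\mu,\eta}!}.
\]
(ii) The lattice $M^*$ is generated by the $\bar\alpha$ $(\alpha\in\Delta\setminus I)$ and the $v\in\sigma_1$ with $c_v>0$.
\end{prop}

\begin{proof}
Let $\eta\in\cC^-$, and let $\cA$ be the quotient of $\bC[\cM_\eta]$ by its $\epsilon$-power torsion. Then $\cA/\epsilon\cA$ has the same Hilbert series as the generic fiber of $\cM_\eta$. Its dimension is at least $D(\eta)$ by Lemma \ref{lem:M} (ii), and at most $D(\eta)$ by Lemmas \ref{lem:M} (i) and \ref{lem:components}. So the dimension is $D(\eta)$.

The components of this dimension are among the $\cU_\eta\times Y_{b,\mk}$ with $(b,\mk)\in\cT_1(\bar\eta)$. The algebra $\bigotimes_v\widehat\cB_v^{\otimes k_v}$ modulo its torsion is free of rank $\prod_vc_v^{k_v}$ over $\bC[[\epsilon]]$. By Lemma \ref{lem:local}, the completion of $\cA/\epsilon\cA$ at a general point of $\cU_\eta\times Y_{b,\mk}$ is a power series ring over an Artinian ring of length $\prod_vc_v^{k_v}$. This length is therefore the multiplicity of $\cU_\eta\times Y_{b,\mk}$ in $\Spec\cA/\epsilon\cA$.

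Suppose that $\eta\in\Lambda^*$. The morphism $\cU_\eta\times Z^b\times\prod_v\bA^{(k_v)}\to\cM_\eta$ respects the gradings, and the factors have volumes $1/\prod_jh_j(\eta)!$, $J_b(\eta)$ and $1/k_v!$. Hence the left hand side of (i) is the volume of $\Spec\cA/\epsilon\cA$. By Lemma \ref{lem:M} (ii), so is the right hand side.

For any $\eta\in\cC^-$, at least one of the multiplicities is positive. So $\bar\eta$ lies in the subgroup described in (ii). The cone $\cC$ is open and $\sW$-stable, so the $\bar\eta$ include all lattice points of a non-empty open cone in $M_\bR^*$. These points generate $M^*$.
\end{proof}

\section{Evaluation of the archimedean integrals}\label{sec:main}

\subsection{The coefficients $c_v$}

The following three rules suffice for all the examples in \S\ref{sec:appl}.

\begin{prop}\label{prop:c}
(i) If $v\in\sigma_1$ spans a colorless ray of $\sigma$, then $c_v=1$.

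\noindent
(ii) Let $v_0,\dots,v_n$ be the successive points of $\sigma_1$ on a colorless face of dimension two. Then $c_{v_i}=\binom ni$.

\noindent
(iii) If $v\in\sigma_1$ spans a ray $\tau$ of $\sigma$ with $I(\tau)=I\cup\{\alpha\}$ and $\bar\alpha=2v$, then $c_v=2$.
\end{prop}

\begin{proof}
Let $\tau$ be the face in question. The arc $s_v$ lies in $\cX_\tau$, so we can compute $\cD_v$ from \eqref{eqn:LST}.

Assume that $\tau$ is colorless. By the Weierstrass preparation theorem, each element of $\cD_v(\sA)$ has a unique representative whose $U^I$-component is trivial and for which all $s(f_\lambda)$ $(\lambda\in M\cap\tau^\vee)$ are monic polynomials. Thus $\widehat\cB_v$ classifies the multiplicative families of monic polynomials $s(f_\lambda)$ of degrees $\ip{\lambda,v}$ with $s(f_\omega)=z$.

In case (i), the monoid $M\cap\tau^\vee$ is generated by $M\cap\tau^\perp$ and $\omega$, so there is exactly one family. In case (ii), it is generated by $M\cap\tau^\perp$ and by $\omega$, $\lambda_1$, $\lambda_2$, where $\ip{\lambda_1,v_i}=i$ and the only relation is $\lambda_1+\lambda_2=n\omega$. The families form the fiber over $z^n$ of the multiplication $\bA^{(i)}\times\bA^{(n-i)}\to\bA^{(n)}$, which is finite and flat of degree $\binom ni$.

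In case (iii) we have $\ip{\varrho^I,\alpha}=2$, so $\alpha$ is orthogonal to $I$ by \eqref{eqn:two}. Under the ${\rm SL}(2)$ attached to $\alpha$, the vector $f=f_\omega$ generates a module with weight basis $f,f',f''$. We normalize the basis so that the root subgroup acts by $f'\mapsto f'+tf$ and $ff''-f'^2$ is invariant. This invariant is zero or a highest weight vector. Hence
\[
ff''-f'^2=\kappa(\epsilon)f_m
\]
with $\kappa\in\epsilon\bC[\epsilon]$ and $m\in M\cap\tau^\perp$. The power $f^k$ generates a module of dimension $2k+1$. So the description of $\bC[\Sigma_\tau]$ in \S\ref{subsec:degen} shows that it is generated over $\bC[\epsilon][M\cap\tau^\perp]$ by $f,f',f''$, subject to this single relation.

By Weierstrass preparation and division, each element of $\cD_v(\sA)$ has a unique representative with trivial $U^{I(\tau)}$-component and with
\[
s(f_\lambda)=1\ \ (\lambda\in M\cap\tau^\perp),\qquad s(f)=z-z_0,\qquad s(f')=w\in\gm .
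\]
The equation $(z-z_0)s(f'')=w^2+\kappa(\epsilon)$ has a solution, necessarily unique, if and only if its right hand side is zero. Thus $\widehat\cB_v=\bC[[\epsilon]][w]/(w^2+\kappa(\epsilon))$, which has rank $2$.
\end{proof}

\subsection{The main result}

\begin{thm}\label{thm:main}
Let $G$ be a split connected reductive group over $F=\bR$ or $\bC$. Let $X=\Spec\Sym V/(E)$ be a spherical complete intersection for its dual group. Let $I$, $A_X$ and $\sigma_1$ be as in \S\ref{subsec:cones}, and let $c_v$ be the integers \eqref{eqn:defc}. If ${\rm Re}\ip{\mu,\nu}>0$ for all $\mu\in\wt(V)$, then
\[
\int_{A_X}W^I_\nu(a)\exp\Bigl(-d_F\pi\sum_{v\in\sigma_1}c_va^{2v}\Bigr)\,d^\times a
=\frac{L(\Pi_\nu,V)}{L(\Pi_\nu,E)},
\]
and the integral converges absolutely.
\end{thm}

\begin{proof}
Put $\Gamma_V(\xi)=\prod_{\mu\in\wt(V)}\Gamma(\ip{\mu,\xi})$, and define $\Gamma_E$ in the same way. We first prove
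\begin{equation}\label{eqn:main}
Z(\xi):=\int_{A_X}\Psi^I_\xi(a)\exp\Bigl(-\sum_vc_va^v\Bigr)\frac{da}a=\frac{\Gamma_V(\xi)}{\Gamma_E(\xi)}
\qquad({\rm Re}\,\xi\in\cC).
\end{equation}

We introduce variables $y_\mu$ $(\mu\in\wt(E))$ and $y'_\mu$ $(\mu\in\wt(V))$. Let $\eta\in\cC\cap\Lambda^*$ be strictly antidominant, and set
\begin{align*}
\cP_1&=\sum_jx_j+\sum_{\alpha\notin I}a^{\bar\alpha}P_\alpha(x)+\sum_{v\in\sigma_1}c_va^v+\sum_\mu y_\mu,&
\mathsf m_1&=a^{\bar\eta}\gamma(x)^\eta\prod_\mu y_\mu^{\ip{\mu,\eta}},\\
\cP_2&=\sum_\mu y'_\mu,&
\mathsf m_2&=\prod_\mu(y'_\mu)^{\ip{\mu,\eta}}.
\end{align*}
Since $\dim X=\ell+r$ by \eqref{eqn:open}, both Laurent polynomials have $\dim V$ variables. We check the assumptions of Lemma \ref{lem:Laurent}, with $p_i$ the exponent of $\mathsf m_i$. For $\cP_2$, assumptions (1) and (2) are clear, with $D=\ip{\det V,\eta}$.

(1) The monomials $x_j$ and $y_\mu$ occur in $\cP_1$. By Proposition \ref{prop:volume} (ii), the exponents of $\cP_1$ therefore generate the whole lattice. Lemma \ref{lem:coef} for $b=\alpha$ and the weight $0$, together with $J_\alpha(0)>0$, shows that some monomial of $P_\alpha$ has no positive exponent. So the cone spanned by the exponents of $\cP_1$ contains the exponent of $a^{\bar\alpha}$. It contains the colorless rays of $\sigma$ by Proposition \ref{prop:c} (i). Hence it contains $\sigma\times\bR_{\ge0}^{\ell}\times\bR_{\ge0}^{\dim E}$, and $p_1$ is an interior point of this set.

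(2) Give degree $1$ to $x_j$ and $y_\mu$, and degree $\ip{\omega,v}$ to $a^v$. By Lemma \ref{lem:omega} (i), $\cP_1$ is homogeneous of degree $1$. The degree of $\mathsf m_1$ is $\ip{\omega-\varrho^I+\det E,\eta}=D$.

(3) By Lemma \ref{lem:coef} and Proposition \ref{prop:volume} (i),
\begin{align*}
[\mathsf m_1]\,e^{\cP_1}
&=\prod_{\mu\in\wt(E)}\frac1{\ip{\mu,\eta}!}\sum_{(b,\mk)\in\cT_1(\bar\eta)}\frac{J_b(\eta)}{\prod_jh_j(\eta)!}\prod_v\frac{c_v^{k_v}}{k_v!}\\
&=\prod_{\mu\in\wt(V)}\frac1{\ip{\mu,\eta}!}=[\mathsf m_2]\,e^{\cP_2}.
\end{align*}
The same holds for all positive integral multiples of $\eta$.

Lemma \ref{lem:Laurent} and \eqref{eqn:Psi} now give $Z(s\eta)\Gamma_E(s\eta)=\Gamma_V(s\eta)$ for $s>0$. By $\sW$-invariance, \eqref{eqn:main} holds on a dense subset of $\cC$. By H\"older's inequality, the set of real $\xi$ for which the integral over $(a,x)$ converges is convex, so it contains $\cC$. Therefore $Z$ converges absolutely and is holomorphic for ${\rm Re}\,\xi\in\cC$. This proves \eqref{eqn:main}.

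Finally, take $\xi=d_F\nu/2$ and replace $a$ by $a^2\omega(d_F\pi)$ in \eqref{eqn:main}. The measure is multiplied by $2^r$, and $a^v$ becomes $d_F\pi a^{2v}$ for $v\in\sigma_1$. The cocharacter $\det V-\det E$ is central in $G$. So Proposition \ref{prop:limit} gives
\[
\Psi^I_\xi(a^2\omega(d_F\pi))=(d_F\pi)^{\ip{\det V-\det E,\xi}}\,d_F^{-\ell}\,W^I_\nu(a).
\]
The integral in the theorem is thus
\[
d_F^{\,\ell+r}(d_F\pi)^{-\ip{\det V-\det E,\xi}}\,\Gamma_V(\xi)/\Gamma_E(\xi).
\]
Since $\ell+r=\dim V-\dim E$, this is $L(\Pi_\nu,V)/L(\Pi_\nu,E)$.
\end{proof}

\section{Explicit formulas for archimedean $L$-factors}\label{sec:appl}

Suppose that $S$ is a free monoid with basis $\lambda_1,\dots,\lambda_r$. Let $v_1,\dots,v_r$ be the dual basis, and write $\omega=\sum_im_i\lambda_i$. Then $\sigma_1=\{v_i\mid m_i=1\}$. Put $c_i=c_{v_i}$ if $m_i=1$, and $c_i=0$ otherwise. Theorem \ref{thm:main} takes the form
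\begin{equation}\label{eqn:free}
\int_{\bR_+^r}W^I_\nu\bigl(\lambda_1(t_1)\cdots\lambda_r(t_r)\bigr)
\prod_{i=1}^re^{-d_F\pi c_it_i^2}\,\frac{2d_F\,dt_i}{t_i}=\frac{L(\Pi_\nu,V)}{L(\Pi_\nu,E)}.
\end{equation}

\subsection{Multiplicity free representations}

\begin{thm}\label{thm:mf}
Let $V$ be a representation of $H$ such that $\cC\ne\emptyset$ and $\Sym V$ is multiplicity free. Let $\lambda_1,\dots,\lambda_r$ be the weights of the highest weight vectors in $\Sym V$ which are irreducible polynomials, and write $\det V+\varrho^I=\sum_im_i\lambda_i$. Then the left hand side of \eqref{eqn:free} equals $L(\Pi_\nu,V)$ for ${\rm Re}\,\nu\in\cC$, with
\[
c_i=\begin{cases}
0&\text{if $m_i\ge2$},\\
2&\text{if $m_i=1$ and $\bar\alpha=2v_i$ for some $\alpha\in\Delta$},\\
1&\text{otherwise}.
\end{cases}
\]
\end{thm}

\begin{proof}
Take $E=0$. Since $\Sym V$ is factorial, $S$ is free with basis $\lambda_1,\dots,\lambda_r$. The prime divisors of $X$ stable under the Borel subgroup are the $\{f_{\lambda_i}=0\}$, and their valuations are the $v_i$. By Luna's description of colors (\cite[\S1.4]{Lu}), each $\alpha\in\Delta\setminus I$ is of one of three kinds:
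\begin{itemize}
\item it moves two of these divisors, and $\bar\alpha=v_i+v_j$ with $i\ne j$;
\item it moves one divisor, and $\bar\alpha=v_i$;
\item it moves one divisor, which no other simple root moves, and $\bar\alpha=2v_i$.
\end{itemize}
In the second case $m_i\ge2$ by Lemma \ref{lem:omega}. Hence every $v_i$ with $m_i=1$ is covered by Proposition \ref{prop:c} (i) or (iii).
\end{proof}

The weights $\lambda_i$ of all multiplicity free representations are listed in \cite{Kn2}. For the tensor product on ${\rm GL}(n)\times{\rm GL}(n-1)$, all $c_i$ vanish. For the tensor product on ${\rm GL}(n)\times{\rm GL}(n)$, and for $V=\bC^n\oplus\wedge^2\bC^n$ with two scalar actions, we get $(c_i)=(0,\dots,0,1)$. In these three cases $I=\emptyset$, and for $F=\bR$ we obtain the theorems of Stade \cite{St1}, \cite{St2}. The last one is the class one Bump-Friedberg integral. For $V=\Sym^2\bC^n$ we get $I=\emptyset$ and $(c_i)=(2,\dots,2,1)$.

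\subsection{Classical groups}

Let $V=\bC^p\otimes\bC^m$, and take one of
\begin{align*}
H&={\rm Sp}(p)\times{\rm GL}(m),&E&=\wedge^2\bC^m&&(2m\le p),\\
H&={\rm SO}(p)\times{\rm GL}(m),&E&=\Sym^2\bC^m&&(2m<p),
\end{align*}
where $E$ is spanned by the entries of the Gram matrix. By the theory of harmonic polynomials (\cite{Ho}), $X$ is a spherical complete intersection, and $R=\bigoplus_\lambda V_\lambda\boxtimes V_\lambda$ with $\lambda$ running over the partitions with at most $m$ parts. Thus $A_X$ is the torus $\{{\rm diag}(a_1,\dots,a_m)\}$, embedded in both factors of $G$.

The coefficients of $\omega$ are $2,\dots,2,p-2m+2$ in the first case, and $2,\dots,2,p-2m$ in the second. So there is no exponential factor in \eqref{eqn:free} unless $p=2m+1$. In that case Proposition \ref{prop:c} (iii) gives the factor $\exp(-2d_F\pi a_m^2)$. For $F=\bR$, the cases $p=2m$ and $p=2m+1$ are the formulas of Ishii and Stade for ${\rm SO}(2m+1)\times{\rm GL}(m)$ \cite{IS1} and for ${\rm Sp}(2m)\times{\rm GL}(m)$ \cite{IS2}.

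\subsection{Spin groups and exceptional groups}

Let $H=H'\times\bC^\times$, where $H'$ is simple and simply connected and $\bC^\times$ acts on $V$ by scalars. For the representations $V$ in the table below, the highest weight vectors of $\Sym V$ form a polynomial algebra (\cite{Bri}). Its generators are the basic invariants, whose degrees $e$ are given in the third column, and the vectors whose weights and degrees are given in the fourth column. The fundamental weights $\varpi_i$ are numbered as in Bourbaki.

Let $E$ be the span of the basic invariants, so that $X$ is the nilcone. The highest weight vectors of $R$ form a polynomial algebra, so $R$ is a normal domain (\cite{Po}). The entries of the fourth column are linearly independent, so $R$ is multiplicity free. The last column is computed from the definition of $\omega$ and Proposition \ref{prop:c} (i), (iii). An asterisk means that $I=\emptyset$.

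\begin{center}\small
\begin{tabular}{lclll}
\toprule
$H'$&$\dim V$&$e$&$\lambda_i=(\lambda_i';n_i)$&$c_i$\\
\midrule
$G_2$&7&2&$(\varpi_1;1)$&0\\
${\rm Spin}(7)$&8&2&$(\varpi_3;1)$&0\\
${\rm Spin}(9)$&16&2&$(\varpi_4;1),(\varpi_1;2)$&0,0\\
${\rm Spin}(10)$&16&&$(\varpi_5;1),(\varpi_1;2)$&0,0\\
$E_6$&27&3&$(\varpi_1;1),(\varpi_6;2)$&0,0\\
${\rm Sp}(6)^*$&14&2,3&$(\varpi_2;1),(\varpi_2;2),(\varpi_1+\varpi_3;3)$&1,1,0\\
$F_4$&26&2,3&$(\varpi_4;1),(\varpi_4;2),(\varpi_3;3)$&1,1,0\\
${\rm Sp}(6)^*$&14&4&$(\varpi_3;1),(\varpi_3;3),(2\varpi_1;2),(2\varpi_2;4)$&1,1,2,2\\
${\rm SL}(6)^*$&20&4&$(\varpi_3;1),(\varpi_3;3),(\varpi_1+\varpi_5;2),(\varpi_2+\varpi_4;4)$&1,1,0,0\\
${\rm Spin}(12)$&32&4&$(\varpi_6;1),(\varpi_6;3),(\varpi_2;2),(\varpi_4;4)$&1,1,0,0\\
$E_7$&56&4&$(\varpi_7;1),(\varpi_7;3),(\varpi_1;2),(\varpi_6;4)$&1,1,0,0\\
${\rm Spin}(11)^*$&32&4&$(\varpi_5;1),(\varpi_5;3),(\varpi_1;2),(\varpi_2;2),(\varpi_3;4),(\varpi_4;4)$&1,1,0,0,0,0\\
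\bottomrule
\end{tabular}
\end{center}

\medskip
The formula \eqref{eqn:free} now gives the following.

\begin{thm}\label{thm:table}
Let $(H',V)$ be an entry of the table. Let $\Pi_\nu$ be a class one principal series representation of the split adjoint group over $F$ with dual group $H'$. If ${\rm Re}(s+\ip{\mu,\nu})>0$ for all $\mu\in\wt(V)$, then
\[
\int_{\bR_+^r}W^I_\nu\bigl(\lambda'_1(t_1)\cdots\lambda'_r(t_r)\bigr)
\prod_{i=1}^rt_i^{d_Fn_is}e^{-d_F\pi c_it_i^2}\,\frac{2d_F\,dt_i}{t_i}
=\frac{L(s,\Pi_\nu,V)}{\prod_e\Gamma_F(es)}.
\]
\end{thm}

Let $F=\bR$, and write $W_\nu(y_1,y_2,\dots)$ for the value of $W_\nu$ at $\prod_i\varpi_i(y_i)$. In the last five rows, the integration over $t_1t_2=y$ produces the factor $2y^{2s}K_s(2\pi y)$. The last row then becomes the formula for ${\rm PGSp}(10,\bR)$ stated in the introduction. The row ${\rm SL}(6)$ becomes the following formula on ${\rm PGL}(6,\bR)$:
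\[
2^4\int_{\bR_+^3}W_\nu(y_1,y_2,y_3,y_2,y_1)K_s(2\pi y_3)\,(y_1y_2^2y_3)^{2s}\,\frac{dy}y
=\frac{L(s,\Pi_\nu,\wedge^3)}{\Gamma_\bR(4s)}.
\]

\subsection{A monoid which is not free}

Let $H={\rm SL}(2)^3\times\bC^\times$ and $V=(\bC^2)^{\otimes3}$, and let $E$ be spanned by the hyperdeterminant. By the classical description of the covariants of a trilinear form, $X$ is a spherical complete intersection (cf. \cite{CV}). The monoid $S$ is generated by
\[
\lambda_0=(1,1,1;1),\quad\lambda_1=(2,0,0;2),\quad\lambda_2=(0,2,0;2),\quad\lambda_3=(0,0,2;2)
\]
and $\frac12(\lambda_1+\lambda_2+\lambda_3)$. We have $I=\emptyset$ and $\omega=\lambda_0+\frac12(\lambda_1+\lambda_2+\lambda_3)$. In the coordinates $a=\prod_i\lambda_i(t_i)$ we have $a^{\bar\alpha_i}=t_0t_i^2$, and Proposition \ref{prop:c} (i), (ii) give
\[
\sum_{v\in\sigma_1}c_va^v=t_0+(t_1+t_2+t_3)^2 .
\]
For $\eta=(0,0,0;1)$, Proposition \ref{prop:volume} (i) is the equality $15+3\cdot3=4!$.

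Let $F=\bR$. We put $y_i=t_0t_i^2$ in Theorem \ref{thm:main} and integrate over $t_0$. The result is
\begin{multline*}
4\int_{\bR_+^3}\prod_{i=1}^3W_{\nu_i}(y_i)\Bigl(\frac{y_1y_2y_3}{y_1+y_2+y_3}\Bigr)^s
K_s\bigl(2\pi(y_1+y_2+y_3)\bigr)\frac{dy}y\\
=\frac{L(s,\Pi_{\nu_1}\times\Pi_{\nu_2}\times\Pi_{\nu_3})}{\Gamma_\bR(4s)},
\end{multline*}
a form of the class one triple product formula (cf. \cite{Ik}).

\end{document}
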